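# Sharp relaxation of gapless lattice dynamics: heavy-tailed spins and Kawasaki dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We introduce a seminorm that is contracted by every translation-invariant reversible dynamics and for which weak Poincaré and Nash inequalities hold in infinite volume. We give two applications, both under strong spatial mixing and in every dimension. First, Langevin dynamics with spins of tail index $\alpha$ relaxes at the single-spin rate $t^{-\alpha/2}$ for every $\alpha>0$, as conjectured by Roberto. Second, we determine the exact $t^{-d/2}$ asymptotics of Kawasaki dynamics for interacting lattice gases, and prove a local limit theorem for their space-time correlations. No gradient condition is assumed, and mixing is needed only at the given chemical potential.

## 1. Setting and results

### 1.1 Gibbs measures

Consider spins on $\mathbb Z^d$ with a priori law $\nu$ and a bounded, translation-invariant interaction of finite range $r$. Distances are in $\ell^\infty$, and $B_n=[-n,n]^d\cap\mathbb Z^d$. Local functions are always bounded. We write $\tau_x$ for translation of functions by $x$, and $\operatorname{osc}_y f$ for the oscillation of $f$ in the spin at $y$. The Gibbs kernel in a finite set $\Lambda$ is $\mu_\Lambda$, so $\mu_\Lambda f$ is a function of the spins outside $\Lambda$.

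Fix an integer $L_0\ge1$. A set is *regular* if it is a union of cubes from one translate of the grid of mesh $L_0$. We assume strong mixing:

**(SM)** There are $C,\gamma>0$ such that, for every finite regular $\Lambda$, every $y\notin\Lambda$, and every $f$ depending on the spins in $\Delta\subset\Lambda$,
$$\operatorname{osc}_y(\mu_\Lambda f)\le C|\Delta|\,\|f\|_\infty\, e^{-\gamma\operatorname{dist}(y,\Delta)} .$$

There is then a unique Gibbs measure $\mu$, and it is translation invariant. We write $\|\cdot\|$ for the $L^2(\mu)$ norm, $\mu(f;g)$ for covariance, and $E_A$ for conditional expectation given the spins in $A$. Constants $C,c>0$ may change from line to line.

### 1.2 Heavy tails

Let $\sigma_x\in\mathbb R$, let $\nu(ds)\propto e^{-V(s)}ds$ with $V$ continuous, and let the interaction be Lipschitz. The Langevin (Glauber) semigroup $P_t$ has Dirichlet form $\mathcal E(u)=\sum_x\|\partial_xu\|^2$. Its domain consists of all $u\in L^2(\mu)$ whose weak derivatives make this sum finite. By monotone convergence of forms, $P_t$ is the strong limit of the finite-volume dynamics.

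Building on Bobkov and Zegarlinski [BoZ], Roberto [R] studied $V=(1+\alpha)\log U$ with $U$ positive and convex. His covariance mixing hypothesis implies (SM) with $L_0=1$, because changing a boundary spin multiplies the measure by a bounded local density. He obtained the bound $\operatorname{Var}(P_tf)\le Ct^{-\alpha/2+d+\varepsilon}$, which gives no decay for $\alpha\le2d$, and conjectured that the correct exponent is $\alpha/2$. I know of no later improvement.

**Theorem 1.** *Assume (SM) with $L_0=1$. Suppose that $e^{-V}$ is within constant factors of a unimodal function, and that $\nu(|s|>R)=O(R^{-\alpha})$ for some $\alpha>0$. Then every bounded $f$ depending on the spins in $B_n$ satisfies*
$$\operatorname{Var}(P_tf)\le C_n\|f\|_\infty^2\,t^{-\alpha/2}\qquad(t>0).$$
*If $e^{-V(s)}\asymp(1+|s|)^{-1-\alpha}$ and $f$ is a bounded, strictly increasing function of $\sigma_0$, then $\operatorname{Var}(P_tf)\asymp t^{-\alpha/2}$ as $t\to\infty$.*

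This covers all the potentials $V=(1+\alpha)\log U$ above: $U^{-1-\alpha}$ is unimodal, and its integrability forces $U(s)\ge c(1+|s|)$.

### 1.3 Kawasaki dynamics

Now let the spins be occupation variables $\eta_x\in\{0,1\}$, with the chemical potential included in the interaction. Let $u^x$ and $u^{xy}$ denote $u$ evaluated after flipping $\eta_x$, or after exchanging $\eta_x$ and $\eta_y$. Put $\nabla_xu=u^x-u$ and $\nabla_{xy}u=u^{xy}-u$. The generator and Dirichlet form are
$$\mathcal L=\sum_bc_b\nabla_b,\qquad \mathcal E(u)=\tfrac12\sum_b\mu\big(c_b(\nabla_bu)^2\big),$$
where $b$ runs over nearest-neighbour bonds. The rates $c_b$ are local, strictly positive and translation covariant, and satisfy detailed balance. We enlarge $r$ so that it also bounds their range. Set
$$\rho=\mu(\eta_0),\qquad m(f)=\sum_x\mu(f;\eta_x),\qquad\chi=m(\eta_0).$$
The Green–Kubo diffusion matrix [Sp] is the symmetric matrix defined by
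$$q\cdot Dq=\frac1{2\chi}\inf_{g\text{ local}}\sum_{i=1}^d\mu\Big(c_{0,e_i}\Big[q_i(\eta_0-\eta_{e_i})+\sum_x\nabla_{0,e_i}\tau_xg\Big]^2\Big).$$

**Theorem 2.** *Assume (SM). Then $\chi>0$ and $D$ is positive definite. Let $p_t(x)=(4\pi t)^{-d/2}(\det D)^{-1/2}e^{-x\cdot D^{-1}x/4t}$. For all local $f,g$, as $t\to\infty$,*
$$\Big\|P_tf-\mu f-\frac{m(f)}\chi\sum_xp_t(x)(\eta_x-\rho)\Big\|=o(t^{-d/4}),\tag{1}$$
$$\operatorname{Var}(P_tf)=\frac{m(f)^2}{\chi\sqrt{(8\pi t)^d\det D}}+o(t^{-d/2}),\tag{2}$$
$$\sup_x\Big|\mu(\tau_xg;P_tf)-\frac{m(f)m(g)}\chi\,p_t(x)\Big|=o(t^{-d/2}).\tag{3}$$

**Previous results.** For product measures, Bertini and Zegarlinski [BeZ] proved $t^{-d/2}$ decay for simple exclusion, and Janvresse, Landim, Quastel and Yau [JLQY] proved (2) for zero-range processes. Gu and Yang [GY] recently proved (2) for non-gradient exclusion reversible under Bernoulli measures. They obtain a power saving in the error term, which we do not.

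For interacting Gibbs measures, the best bound I know is $C_\varepsilon t^{-d/2+\varepsilon}$, due to Cancrini, Cesi and Roberto [CCR], improving [CM]. Even the order $t^{-d/2}$ was open; see the introduction of [GY]. The hydrodynamic limit under mixing conditions is due to Varadhan and Yau [VY].

Theorem 2 assumes mixing at one chemical potential only, and does not use the canonical spectral gap of [LY]. It applies to every finite-range interaction at high temperature or low density. For the ferromagnetic nearest-neighbour Ising lattice gas it applies:

- in every dimension, at every density, for all $\beta<\beta_c$, by [DSS];
- in $d=2$, at every temperature and field outside the closed coexistence line, by [MOS, SS].

### 1.4 The method

Weak Poincaré and Nash inequalities bound the variance by the energy and an auxiliary seminorm. They imply decay if that seminorm stays bounded along the semigroup [L, RW]. In infinite volume the oscillation is too small for the inequalities to hold. The seminorm $\sum_x\operatorname{osc}_x u$ is large enough, but is not known to stay bounded except in special models [BeZ].

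Call $h$ a *density* if it is bounded, $h\ge0$ and $\mu h=1$, and put $\operatorname{Ent}h=\mu(h\log h)$. For $u\in L^2(\mu)$, let $\Phi(u)\in[0,\infty]$ be the smallest number such that
$$\sum_{x\in\mathbb Z^d}\mu(h;\tau_xu)^2\le\Phi(u)^2\operatorname{Ent}h\qquad\text{for all densities }h.\tag{4}$$
This seminorm is contracted because entropy decreases. It also converts a bound on *information per site* into a variance bound, with no volume factor. For Kawasaki dynamics we obtain the Nash inequality
$$\operatorname{Var}u\le C\,\mathcal E(u)^{d/(d+2)}\,\Phi(u)^{4/(d+2)}\qquad(\Phi(u)<\infty).\tag{5}$$

Section 2 develops the seminorm. Section 3 proves Theorem 1, and Sections 4–6 prove Theorem 2.

## 2. The seminorm

This section applies to both models. Define $\Psi(u)$ as in (4), with $\mathcal E(\sqrt h)$ in place of $\operatorname{Ent}h$ and with $\sqrt h\in D(\mathcal E)$. Both $\Phi$ and $\Psi$ are translation-invariant seminorms vanishing on constants. They are lower semicontinuous on $L^2(\mu)$, hence countably subadditive. Put $\bar P_t=t^{-1}\int_0^tP_s\,ds$.

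**Lemma 3.**

(a) $\Phi(P_tu)\le\Phi(u)$ *and* $\Phi(\bar P_tu)\le\min\{\Phi(u),\,t^{-1/2}\Psi(u)\}$.

(b) $\operatorname{Var}(P_{2t}u)\le\operatorname{Var}(P_t\bar P_tu)$.

(c) $\sum_x\mu(v;\tau_xu)^2\le\min\{\Phi(u)^2\|v\|^2,\ \Psi(u)^2\mathcal E(v)\}$ *for* $v\in D(\mathcal E)$.

*Proof.* (a) It suffices to test (4) on densities bounded away from zero. We have $\mu(h;\tau_xP_su)=\mu(P_sh;\tau_xu)$. Apply Jensen's inequality to the time average, and use the standard entropy dissipation bound
$$\operatorname{Ent}(P_th)+4\int_0^t\mathcal E(\sqrt{P_sh})\,ds\le\operatorname{Ent}h.$$

(b) Use the spectral theorem and $e^{-s}\le(1-e^{-s})/s$.

(c) For bounded $v$, take $h=1+\delta(v-\mu v)$ and let $\delta\to0$. The general case follows by truncation. ∎

We will use the following form of the entropy inequality. If bounded variables $X_i$ satisfy $\log\pi(e^{\sum\theta_iX_i})\le K\sum\theta_i^2$ for all finitely supported $\theta$, then every $\pi$-density $h$ satisfies
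$$\sum_i\pi(hX_i)^2\le4K\,\pi(h\log h).\tag{6}$$
To see this, take $F=\sum\theta_iX_i$ with $\theta_i=\pi(hX_i)/2K$ in $\pi(hF)\le\pi(h\log h)+\log\pi(e^F)$.

For $n\ge1$, an *$n$-atom* is a bounded function $g$ of the spins in $B_{n+r}$ with $\mu_{B_n}g=0$.

**Lemma 4.**

(a) *If $f$ depends on the spins in $B_k$, then $f-\mu f=\sum_{n\ge k}g_n$, where $g_n$ is an $n$-atom and $\|g_n\|_\infty\le C_ke^{-cn}\|f\|_\infty$.*

(b) *Let $g$ be an $n$-atom with $|g|\le1$ and $\mu_{B_n}(g^2)\le p\le1$. Let $v$, with $|v|\le1$, depend only on spins in $\{y:y_1>n\}$. Then*
$$\Phi(gv)^2\le Cn^d/\log(e/p).$$

*In particular, $\Phi(f)<\infty$ for every local $f$.*

*Proof.* (a) Take $g_k=f-\mu_{B_k}f$, and $g_n=\mu_{B_{n-1}}f-\mu_{B_n}f$ for $n>k$. Summing (SM) over the boundary of a regular cube between $B_{n-L_0}$ and $B_n$ gives $\|\mu_{B_n}f-\mu f\|_\infty\le C_ke^{-cn}\|f\|_\infty$.

(b) Put $K=\log(e/p)$. A centred variable $X$ with $|X|\le1$ and $\mathbb EX^2\le p$ satisfies
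$$\log\mathbb Ee^{\theta X}\le\min\{|\theta|,\tfrac12p\theta^2e^{|\theta|}\}\le2\theta^2/K.$$
Here we use the first bound when $|\theta|\ge K/2$ and the second otherwise.

Consider a finite sum $F=\sum\theta_x\tau_x(gv)$ over one coset of $(2n+r+1)\mathbb Z^d$. Choose an index $x$ with $x_1$ minimal. The only factor in $F$ that depends on the spins in $x+B_n$ is $\tau_xg$. Integrating out this box and repeating gives $\log\mu(e^F)\le2\sum\theta_x^2/K$. Apply (6) and sum over the cosets. ∎

**Lemma 5.** *Let $a>0$. Let $y\ge0$ be nonincreasing on $[0,t]$ and $C^1$ on $(0,t]$. Suppose that*
$$y(s)\le-C_0R^2y'(s)+MR^{-a}$$
*for all $s\in(0,t]$ and all integers $R\in[R_0,\sqrt t]$. Then $y(t)\le C(M+y(0))t^{-a/2}$, where $C=C(a,C_0,R_0)$.*

*Proof.* We may assume $aC_0\ge1$. For $s$ above a constant $s_0$, take $R=\lfloor(s/aC_0)^{1/2}\rfloor$. This gives $(s^ay)'\le CMs^{a/2-1}$. Integrate from $s_0$ to $t$. For $t\le s_0$, use $y(t)\le y(0)$. ∎

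## 3. Proof of Theorem 1

Partition $\mathbb R$ into the central cell $[-R,R]$ and consecutive intervals of length $1/R$. Let $\zeta_x$ be the cell containing $\sigma_x$. For large $R$, its Shannon entropy satisfies
$$H(\zeta_0)\le CR^{-\alpha}\log R.\tag{7}$$
To prove this, give the central cell weight $q=1-R^{-\alpha}$, and the $k$-th cell on either side weight $q=R^{-\alpha}/4k^2$. The total weight is at most one, so $H(\zeta_0)\le-\mu(\log q(\zeta_0))$. The law of $\sigma_0$ is comparable to $\nu$, and $k\le R|s|$ on the $k$-th cell. Thus $H(\zeta_0)\le CR^{-\alpha}+C\int_{|s|>R}\log|s|\,d\nu$, which gives (7).

**Lemma 6.** *Let $R\ge R_0$, a sufficiently large constant. Let $\pi$ be $\mu_\Lambda$, with any boundary condition, conditioned on any value $z$ of $\zeta_\Lambda$. Then, uniformly in these choices,*
$$\operatorname{Var}_\pi u\le CR^2\sum_{x\in\Lambda}\pi\big((\partial_xu)^2\big).$$
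*For fixed local $u$, the oscillation of $\pi(u)$ over boundary conditions tends to zero as $\Lambda\uparrow\mathbb Z^d$, uniformly in $z$.*

*Proof.* We use a block contraction argument of Dobrushin–Shlosman type. Let $\pi_Q$ resample $Q\subset\Lambda$ under $\pi$, where $Q$ lies in a cube of side $L$.

*Coupling.* Let $Q'\subset Q$ be the sites whose cell is central, and pin every other spin of $Q$ at a point of its cell. In total variation, $\pi_Q$ is within $C_L(R^{-1}+R^{-\alpha})$ of the product of $\mu_{Q'}$, with this pinning, and the measures $\nu(\cdot\,|\,z_x)$, $x\in Q\setminus Q'$. This holds because the interaction is Lipschitz and the central cell has probability $1-O(R^{-\alpha})$.

Now change one exterior spin, at $y$. Apply (SM) to the sites of $Q'$ at distance more than $(2d/\gamma)\log L$ from $y$. For $R\ge R_0(L)$, this couples the two versions of $\pi_Q$ with at most $C(\log L)^d$ disagreements in expectation.

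*Contraction.* Let $\mathsf K$ be the average of $\pi_{Q\cap\Lambda}$ over the $N$ cubes $Q$ of side $L$ that meet $\Lambda$. Oscillations at sites of $\Lambda$ are now taken within their cells. Suppose $\operatorname{osc}_xu\le ae^{-|x|/L}$ for all $x\in\Lambda$. A site $y\in\Lambda$ belongs to $L^d$ cubes, and is within distance $r$ of at most $CL^{d-1}$ others. Hence
$$\operatorname{osc}_y(\mathsf Ku)\le ae^{-|y|/L}\Big(1-\frac{L^d-CL^{d-1}(\log L)^d}N\Big).$$
Fix $L$ so that the last factor is at most $1-\kappa$, where $\kappa=L^d/2N$. For $y\notin\Lambda$ we likewise get $\operatorname{osc}_y(\mathsf Ku)\le\operatorname{osc}_yu+C\kappa ae^{-|y|/L}$.

Iterating gives $\operatorname{osc}_y\pi(u)\le C_ue^{-|y|/L}$ once $\Lambda$ contains the support of $u$. Summing over $y\notin\Lambda$ proves the second assertion. Iteration also gives $\|\mathsf K^nu-\pi u\|_\infty=O((1-\kappa)^n)$ for every bounded $u$. Since $\mathsf K$ is self-adjoint, its spectral gap is at least $\kappa$. That is,
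$$\operatorname{Var}_\pi u\le2L^{-d}\sum_Q\pi\big(\operatorname{Var}_{\pi_{Q\cap\Lambda}}u\big).$$

*One block.* A unimodal density $p$ on an interval of length $l$ has Poincaré constant at most $l^2$. Indeed, if $s_0$ is a mode, then $(u(s)-u(s_0))^2p(s)\le l\int(u')^2p$, and we integrate over $s$. So every $\nu(\cdot\,|\,z_x)$ has Poincaré constant at most $CR^2$. Each block measure has density bounded above and below with respect to a product of these measures, so it also has constant at most $CR^2$. ∎

**Proposition 7.** *For $R\ge R_0$ and $u\in D(\mathcal E)$,*
$$\operatorname{Var}u\le CR^2\mathcal E(u)+CR^{-\alpha}(\log R)\,\Phi(u)^2.$$

*Proof.* Assume $\mu u=0$. Lemma 6 gives $\|u-\mu(u\,|\,\zeta_\Lambda,\sigma_{\Lambda^c})\|^2\le CR^2\mathcal E(u)$. It also gives $\mu(u\,|\,\zeta_\Lambda,\sigma_{\Lambda^c})-\mu(u\,|\,\zeta_\Lambda)\to0$ in $L^2$, first for local $u$ and then for all $u$ by density. It remains to bound $\|\mu(u\,|\,\zeta_{B_k})\|$ uniformly in $k$.

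Let $p_z=\mu(\zeta_{B_N}=z)$. Apply (4) to $h=\mathbf 1\{\zeta_{B_N}=z\}/p_z$ and average with weights $p_z$:
$$|B_{N-k}|\,\|\mu(u\,|\,\zeta_{B_k})\|^2\le\sum_x\|\mu(\tau_xu\,|\,\zeta_{B_N})\|^2\le\Phi(u)^2H(\zeta_{B_N})\le\Phi(u)^2|B_N|H(\zeta_0).$$
Let $N\to\infty$ and use (7). ∎

The next lemma cancels the logarithm.

**Lemma 8.** *If $f$ depends on the spins in $B_k$, then $\Phi(\bar P_tf)^2\le C_k\|f\|_\infty^2/\log t$ for large $t$.*

*Proof.* Let $g$ be an $n$-atom with $|g|\le1$. Put $B=B_n$ and $G=\{|\sigma_x|\le R\text{ for all }x\in B\}$. Split $g=J+S$, where
$$J=\mathbf 1_G\big(g-\mu_B(g\,|\,G)\big),\qquad S=g\mathbf 1_{G^c}+\mathbf 1_G\,\mu_B(g\,|\,G).$$
The function $S$ is an $n$-atom with $|S|\le1$ and $\mu_B|S|\le2\mu_B(G^c)\le Cn^dR^{-\alpha}$. For $p=\min\{1,Cn^dR^{-\alpha}\}$ we have $\log R\le Cn\log(e/p)$. Lemma 4 therefore gives $\Phi(S)^2\le Cn^{d+1}/\log R$.

For a density $h=\psi^2$, put $\bar\psi=\mu_B(\psi\,|\,G)$. Since $\mu_BJ=0$, Cauchy–Schwarz and Lemma 6 give
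$$\mu(hJ)^2=\mu\big(J(\psi^2-\bar\psi^2)\big)^2\le16\|\mathbf 1_G(\psi-\bar\psi)\|^2\le CR^2\sum_{x\in B}\|\partial_x\psi\|^2.$$
Summing over translates gives $\Psi(J)^2\le Cn^dR^2$. With $R=t^{1/4}$, Lemma 3(a) yields $\Phi(\bar P_tg)^2\le Cn^{d+1}/\log t$. Now sum over the atoms in Lemma 4(a). ∎

*Upper bound.* Let $t$ be large and $y(s)=\operatorname{Var}(P_s\bar P_tf)$. By Proposition 7 and Lemmas 3(a) and 8,
$$y\le-CR^2y'+C_n\|f\|_\infty^2R^{-\alpha}\qquad(R_0\le R\le\sqrt t).$$
Lemmas 5 and 3(b) give the claim. For bounded $t$ it is trivial.

*Lower bound.* Let $\psi=\min\{1,(\sigma_0/R-1)_+\}$. Since $f(+\infty)>\mu f$, for large $R$ we have
$$\mu(f;\psi)\ge cR^{-\alpha},\qquad\mu(\psi>0)\le CR^{-\alpha},\qquad\mathcal E(\psi)\le CR^{-\alpha-2}.$$
Also,
$$\mu|\psi-P_t\psi|=2\mu\big((\psi-P_t\psi)_+\big)\le2\sqrt{\mu(\psi>0)\,t\,\mathcal E(\psi)}\le CR^{-\alpha-1}\sqrt t.$$
Taking $R$ to be a large multiple of $\sqrt t$ gives $\mu(P_tf;\psi)\ge cR^{-\alpha}$. Cauchy–Schwarz then gives $\operatorname{Var}(P_tf)\ge ct^{-\alpha/2}$. ∎

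## 4. The upper bound for Kawasaki dynamics

We show that the configurations at times $0$ and $t$ share $O(t^{-d/2})$ information per site.

### 4.1 Equilibrium estimates

The one substantial result we import is the log-Sobolev inequality for spin flips [SZ, MO, LY]. Under (SM), for every finite regular $\Lambda$ and every boundary condition,
$$\operatorname{Ent}_{\mu_\Lambda}(\psi^2)\le C\sum_{x\in\Lambda}\mu_\Lambda\big((\nabla_x\psi)^2\big).$$
For $L_0>1$, apply the usual theorem with each grid cube regarded as one spin.

Let $A$ be regular, possibly infinite or empty. For local $f$, (SM) implies that $\mu_{\Lambda\setminus A}f\to E_Af$ uniformly along growing cubes $\Lambda$ from the same grid. Hence, uniformly in $A$, for local $f,F$ and densities $h$,
$$\operatorname{osc}_y(E_A\tau_xf)\le C_fe^{-\gamma|x-y|},\tag{8}$$
$$\operatorname{Ent}h-\operatorname{Ent}(E_Ah)\le C\sum_{x\notin A}\|\nabla_x\sqrt h\|^2,\tag{9}$$
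$$\log E_Ae^{F-E_AF}\le C\sum_y(\operatorname{osc}_yF)^2.\tag{10}$$
The last bound is Herbst's consequence of the log-Sobolev inequality. It implies $\operatorname{Var}F\le C\sum_y(\operatorname{osc}_yF)^2$.

Put $N_x=x+B_{r+1}$. Flips and exchanges have uniformly bounded Radon–Nikodym derivatives under $\mu$. If $N_x\subset A$, then $E_A$ commutes with the flip at $x$ and with exchanges on bonds at $x$, since their Radon–Nikodym derivatives depend only on the spins in $A$.

**Lemma 9.** *Let $A$ be regular and $A\subset A'$. With sums over those $x$ for which $N_x\subset A'$, every density $h$ and every $u\in L^2(\mu)$ satisfy*
$$\sum_x\big\|\sqrt{E_{A\cup N_x}h}-\sqrt{E_Ah}\big\|^2\le C\big(\operatorname{Ent}E_{A'}h-\operatorname{Ent}E_Ah\big),$$
$$\sum_x\|E_{A\cup N_x}u-E_Au\|^2\le C\big(\|E_{A'}u\|^2-\|E_Au\|^2\big).$$

*Proof.* Replace $h$ by $E_{A'}h$. Condition on the spins in $A$, call the resulting measure $\pi$, and put $\pi'=h\pi/\pi(h)$. Let $I$ range over the events that specify the spins in $N_x\setminus A$, for all $x$. These events have $\pi(I)\ge c$, and each spin affects boundedly many of them. By (10) and (6), the conditional version of the first left-hand side is at most
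$$\pi(h)\sum_I\big(\sqrt{\pi'(I)}-\sqrt{\pi(I)}\big)^2\le C\pi(h)\sum_I(\pi'(I)-\pi(I))^2\le C\,\pi\Big(h\log\frac h{\pi(h)}\Big).$$
Integrate to get the first inequality. For the second, take $h=1+\delta(u-\mu u)$ with $u$ bounded, let $\delta\to0$, and extend by density. ∎

The following moving particle lemma is due to Spohn and Yau [SY]. Our proof is a variant of the Quastel–Yau argument in [Q, §5].

**Lemma 10.** *If $\Gamma$ is a shortest lattice path from $x$ to $y$, then $\|\nabla_{xy}u\|^2\le C|\Gamma|\sum_{b\in\Gamma}\|\nabla_bu\|^2$.*

*Proof.* For paths of bounded length, write the transposition as a product of nearest-neighbour ones. Otherwise choose sites along $\Gamma$, labelled $0,\dots,n$ and including its endpoints, with consecutive path distances between $dr+1$ and $2dr+1$. Given all other spins, the spins at these sites are independent, with activities $\lambda_i\in[C^{-1},C]$. At a constant cost, replace $\lambda_0$ and $\lambda_n$ by $\max_i\lambda_i$. Put
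$$d_{ij}^2=\sum_{\eta:\ \eta_i=1,\ \eta_j=0}(\nabla_{ij}u)^2\prod_{l\ne i,j}\lambda_l^{\eta_l}.$$
Up to a common normalisation and bounded factors, this is the conditional mean of $(\nabla_{ij}u)^2$.

Fix three indices $i,k,j$, and separate the configurations with one particle on them from those with one hole. Then
$$d_{ij}^2=a_{ij}^2+\lambda_kb_{ij}^2,\qquad d_{ik}^2=a_{ik}^2+\lambda_jb_{ik}^2,\qquad d_{kj}^2=a_{kj}^2+\lambda_ib_{kj}^2.$$
Here $a$ and $b$ are weighted $\ell^2$ distances between the values of $u$ at two positions of the particle, respectively the hole. Both satisfy the triangle inequality. So $d_{ij}\le d_{ik}+d_{kj}$ whenever $\lambda_k\le\min(\lambda_i,\lambda_j)$.

Splitting intervals repeatedly at an interior site of largest activity gives $d_{0n}\le\sum_id_{i-1,i}$. Apply Cauchy–Schwarz, integrate, and use the case of bounded length. ∎

Let $R_\ell=\{\ell+1,\dots,2\ell\}^d$ and $\operatorname{Av}_\ell=\ell^{-d}\sum_{y\in R_\ell}\tau_y$. Let $\mathcal E_\Lambda$ be the part of $\mathcal E$ coming from bonds in $\Lambda$. For $y\in R_\ell$, Lemma 10 gives
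$$\sum_x\|\nabla_{x,x+y}u\|^2\le C\ell^2\mathcal E(u),\qquad\sum_{x\in B_{N-2\ell}}\|\nabla_{x,x+y}u\|^2\le C\ell^2\mathcal E_{B_N}(u).\tag{11}$$

### 4.2 Replacing flips by exchanges

Define $w_x=(1-\eta_x)\,\mu_{\{x\}}(\eta_x)/\mu_{\{x\}}(1-\eta_x)$. Then
$$\mu_{\{x\}}(\eta_xu)=\mu_{\{x\}}(w_xu^x),\qquad\mu(w_x)=\rho.\tag{12}$$
Put $\bar\eta=\operatorname{Av}_\ell\eta_0$, $\bar w=\operatorname{Av}_\ell w_0$ and $W_\ell=(\bar\eta-\rho)^2+(\bar w-\rho)^2$. By (10), $\mu(W_\ell)\le C\ell^{-d}$.

**Lemma 11.** *If $A$ contains $N_x$ and is disjoint from $x+R_\ell$, then every density $h$ satisfies*
$$\|\nabla_x\sqrt{E_Ah}\|^2\le C\ell^{-d}\sum_{y\in R_\ell}\|\nabla_{x,x+y}\sqrt h\|^2+C\mu(h\,\tau_xW_\ell).$$

*Proof.* Take $x=0$. On $\{\eta_0=1\}$, identity (12) at $y\in R_\ell$ gives
$$E_A(w_yh^{0y})=E_A(\eta_yh^0)=\big(E_A(\eta_yh)\big)^0.$$
By the triangle inequality in conditional $L^2$, on this event,
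$$\Big|\sqrt{E_A(\bar wh)}-\big(\sqrt{E_A(\bar\eta h)}\big)^0\Big|^2\le\ell^{-d}\sum_{y\in R_\ell}E_A\big(w_y(\nabla_{0y}\sqrt h)^2\big).$$
For $X=\bar\eta$ or $X=\bar w$, the same triangle inequality gives, everywhere,
$$\big|\sqrt{E_A(Xh)}-\sqrt{\rho E_Ah}\big|^2\le\rho^{-1}E_A\big((X-\rho)^2h\big).$$
Combine these bounds and integrate over $\{\eta_0=1\}$. The flip changes $\mu$ by a bounded factor, so this proves the lemma. ∎

**Proposition 12.** *There is $\ell_0$ such that, for $\ell_0\le\ell\le N$ and every density $h$ depending on the spins in $B_{N+r}$,*
$$\operatorname{Ent}h\le C\ell^2\mathcal E_{B_N}(\sqrt h)+C\sum_{x\in B_N}\mu(h\,\tau_xW_\ell)+C\ell N^{d-1}.$$

*Proof.* We use a martingale decomposition in the spirit of [LY], along the half-spaces $H_k=\{x_1\le k\}$. These are regular. Put
$$h_k=E_{H_k}h,\qquad h_{k,x}=E_{H_k\cup N_x}h,\qquad s_k=\operatorname{Ent}h_k.$$
As $k$ runs over $\mathbb Z$, $s_k$ increases from $0$ to $\operatorname{Ent}h$. For any integer $L\ge1$, inequality (9), the boundedness of $\nabla_x$ on $L^2(\mu)$, and Lemma 9 give
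$$s_k-s_{k-L}\le C\!\!\sum_{k-L<x_1\le k}\!\!\|\nabla_x\sqrt{h_k}\|^2\le C\!\!\sum_{k-L<x_1\le k}\!\!\|\nabla_x\sqrt{h_{k,x}}\|^2+C(s_{k+r+1}-s_k),$$
with $C$ independent of $L$. Sum over $k$. The left side becomes $L\operatorname{Ent}h$, and the last term becomes $C(r+1)\operatorname{Ent}h$. Fixing $L$ large, we obtain
$$\operatorname{Ent}h\le C\sum_x\ \max_{x_1\le k<x_1+L}\|\nabla_x\sqrt{h_{k,x}}\|^2.$$
The terms with $x\notin B_{N+r}$ vanish. For $x\in B_{N-2\ell}$ and $\ell\ge L+r$, apply Lemma 11 and (11). Each of the remaining $O(\ell N^{d-1})$ terms is at most $C$. ∎

The term containing $W_\ell$ is linear in $h$. It can therefore be averaged over initial conditions using stationarity.

**Proposition 13.** *For all $u\in L^2(\mu)$ and $t>0$, $\operatorname{Var}(P_tu)\le Ct^{-d/2}\Phi(u)^2$.*

*Proof.* Fix $t$, and let $\Lambda=B_N$ with $N$ large. Let $P^\Lambda_s$ be the dynamics that uses only bonds in $\Lambda$; it is symmetric on $L^2(\mu)$. For $z\in\{0,1\}^\Lambda$ put
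$$p_z=\mu(\eta_\Lambda=z),\qquad h_{z,s}=p_z^{-1}P_s^\Lambda\mathbf 1\{\eta_\Lambda=z\},\qquad y(s)=|\Lambda|^{-1}\sum_zp_z\operatorname{Ent}h_{z,s}.$$
Then $y(0)\le\log2$, $\sum_zp_zh_{z,s}=1$, and $-|\Lambda|y'\ge4\sum_zp_z\mathcal E_\Lambda(\sqrt{h_{z,s}})$. Averaging Proposition 12 over $z$ gives
$$y\le-C\ell^2y'+C\ell^{-d}+C\ell/N.$$
For $N\ge t^{(d+1)/2}$ and $\ell\le\sqrt t$, the last term is at most $C\ell^{-d}$. Lemma 5 gives $y(t)\le Ct^{-d/2}$.

Now assume $\mu u=0$. Apply (4) to each $h_{z,t}$ and average:
$$|\Lambda|^{-1}\sum_{x\in\Lambda}\|E_\Lambda P_t^\Lambda\tau_xu\|^2\le\Phi(u)^2y(t).$$
The summand equals $\|E_{\Lambda-x}P_t^{\Lambda-x}u\|^2$. It tends to $\|P_tu\|^2$ as $\operatorname{dist}(x,\Lambda^c)\to\infty$, by the standard strong convergence of the finite-volume dynamics. Let $N\to\infty$. ∎

Since $\operatorname{Var}u\le2t\mathcal E(u)+\operatorname{Var}(P_tu)$, optimising over $t$ proves (5).

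## 5. A Boltzmann–Gibbs principle

Call a family $(f_\ell)$ *negligible*, written $f_\ell\approx0$, if for every $\theta>0$ there is $C_\theta$ such that, for all large $\ell$,
$$f_\ell=J+S+Z,\qquad\Psi(J)\le C_\theta\ell,\quad\Phi(S)\le\theta,\quad\|Z\|\le C_\theta\ell^{-d}.\tag{13}$$
Negligible families form a vector space. It contains the constants and is stable under translations and under $\operatorname{Av}_\ell$.

**Proposition 14.** *We have $\chi>0$, and $f\approx\frac{m(f)}\chi\operatorname{Av}_\ell\eta_0$ for every local $f$.*

*Proof.* Put $a_x=\eta_x-w_x$. We first prove
$$f\approx\frac{m(f)}\rho\operatorname{Av}_\ell a_0.\tag{14}$$

*Step 1: $f=Fa_0$, where $F$ is local and does not depend on $\eta_0$.* By (12), $m:=m(f)=\mu(F\eta_0)=\mu(Fw_0)$. Let $\ell$ be large and $y\in R_\ell$. Applying (12) at $y$ and then at $0$ gives, for every $u$,
$$\mu\big(F(\eta_0w_y-w_0\eta_y)u\big)=-\mu(F\eta_0w_y\nabla_{0y}u).$$
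For a density $h$ we have $\mu|\nabla_{0y}h|\le C\|\nabla_{0y}\sqrt h\|$. So by (11), the function $J=F(\eta_0\bar w-w_0\bar\eta)$ satisfies $\Psi(J)\le C\ell$. Expanding,
$$J=\rho f-m\operatorname{Av}_\ell a_0+(F\eta_0-m)(\bar w-\rho)-(Fw_0-m)(\bar\eta-\rho).$$

It remains to show that the two products are negligible. Each has the form $gX$, where $g$ is a fixed centred local function and $X$ is $\bar w-\rho$ or $\bar\eta-\rho$. Write $g=\sum g_n$ as in Lemma 4(a), and set
$$S=\sum_{n\le\ell-r}g_n\,X\,\mathbf 1\{|X|\le\ell^{-1/4}\}.$$
Since $X$ depends only on spins in $\{y_1>\ell-r\}$, Lemma 4(b) gives $\Phi(S)\le C\ell^{-1/4}$. By (10), $\mu(|X|>\ell^{-1/4})\le2e^{-c\sqrt\ell}$. Hence $\|gX-S\|\le Ce^{-c\sqrt\ell}$, which proves (14) in this case.

*Step 2: general $f$.* Since $\Phi((\tau_x-1)\operatorname{Av}_\ell a_0)\le C|x|/\ell$, Step 1 extends to translates of $Fa_0$. These are exactly the local functions annihilated by some $\mu_{\{x\}}$.

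Heat-bath dynamics in $B_n$ is irreducible. Thus every $n$-atom equals $\sum_{x\in B_n}(1-\mu_{\{x\}})G$ for some local $G$, and (14) holds for atoms. In the expansion of Lemma 4(a), both $\Phi(g_n)$ and $\sum_x|\mu(g_n;\eta_x)|\le|B_n|\,\|g_n\|_\infty$ are summable in $n$. The tail of the expansion can therefore be put into $S$, uniformly in $\ell$. This proves (14).

*Step 3.* We have $m(a_0)=\rho>0$. Cauchy–Schwarz for the nonnegative form $\sum_x\mu(f;\tau_xg)$ gives $\chi>0$. Applying (14) to $\eta_0$ and to $a_0$ gives $\eta_0\approx(\chi/\rho)a_0$. Apply $\operatorname{Av}_\ell$ and substitute in (14). ∎

For $\phi\in L^2(\mathbb R^d)$, define the fluctuation field
$$Y_\varepsilon\phi=\varepsilon^{d/2}\sum_x(\eta_x-\rho)\int_{[0,1]^d}\phi(\varepsilon(x+y))\,dy.$$
Direct computation and summability of correlations give
$$\|Y_\varepsilon\phi\|\le C\|\phi\|_2,\qquad\mathcal E(Y_\varepsilon\phi)\le C\varepsilon^2\|\nabla\phi\|_2^2,\qquad\mu(Y_\varepsilon\phi\,Y_\varepsilon\psi)\to\chi\int\phi\psi.\tag{15}$$
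For fixed $\phi$, the convergence is uniform over $\|\psi\|_2\le1$. Note also that
$$\tau_x\operatorname{Av}_\ell\eta_0-\rho=\varepsilon^{d/2}Y_\varepsilon\phi_{\varepsilon,\ell,x},\tag{16}$$
where $\phi_{\varepsilon,\ell,x}$ is the uniform probability density on the cube $\varepsilon(x+R_\ell+[0,1]^d)$.

Call a sequence $(v_\varepsilon)$, with $\varepsilon\to0$, *null* if
$$\|v_\varepsilon\|\le C,\qquad\mathcal E(v_\varepsilon)\le C\varepsilon^2,\qquad\mu(v_\varepsilon Y_\varepsilon\phi)\to0\quad\text{for all }\phi\in L^2(\mathbb R^d).$$

**Corollary 15.** *Let $f$ be local.*

(a) *With $\ell=\lfloor\delta\sqrt t\rfloor$,*
$$\lim_{\delta\to0}\limsup_{t\to\infty}\ t^{d/2}\operatorname{Var}\Big(P_t\Big[f-\frac{m(f)}\chi\operatorname{Av}_\ell\eta_0\Big]\Big)=0.$$

(b) *If $(v_\varepsilon)$ is null, then $\sum_{|x|\le K/\varepsilon}\mu(v_\varepsilon;\tau_xf)^2\to0$ for every $K$.*

*Proof.* Use the decomposition (13) provided by Proposition 14.

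(a) Proposition 13 and Lemma 3(a,b) give $\operatorname{Var}(P_tJ)\le Ct^{-d/2-1}\Psi(J)^2$ and $\operatorname{Var}(P_tS)\le Ct^{-d/2}\theta^2$. The contribution of $Z$ vanishes in the limit. So the limsup is at most $C(C_\theta^2\delta^2+\theta^2)$. Let $\delta\to0$ and then $\theta\to0$.

(b) Take $\ell=\lfloor\delta/\varepsilon\rfloor$. By Lemma 3(c), $J$ and $S$ contribute at most $C(C_\theta^2\delta^2+\theta^2)$. The term $Z$ contributes $O(\varepsilon^{-d}\ell^{-2d})=o(1)$.

For fixed $\delta$ and $|x|\le K/\varepsilon$, the functions $\phi_{\varepsilon,\ell,x}$ lie in a compact subset of $L^2(\mathbb R^d)$. On such a set $\mu(v_\varepsilon Y_\varepsilon\phi)\to0$ uniformly. By (16), the block averages therefore contribute $o(1)$. Again let $\delta\to0$ and then $\theta\to0$. ∎

## 6. Homogenization and proof of Theorem 2

We use Tartar's method of oscillating test functions, in the setting of Varadhan's non-gradient method. Give $\mathcal H=L^2(\mu)^d$ the inner product
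$$\langle\omega,\omega'\rangle=\tfrac12\sum_i\mu(c_{0,e_i}\omega_i\omega_i').$$
Write $\nabla_{x,i}=\nabla_{x,x+e_i}$. Define elements of $\mathcal H$ by
$$\kappa^j_i=\delta_{ij}(\eta_0-\eta_{e_i}),\qquad(\mathrm dg)_i=\sum_x\tau_{-x}\nabla_{x,i}g\quad(g\text{ local}).$$
Let $\omega^j$ be the projection of $\kappa^j$ onto the orthogonal complement of all the $\mathrm dg$. The definition of $D$ says that $\langle\kappa^k,\omega^j\rangle=\chi D_{jk}$.

For compactly supported Lipschitz $\psi$ and $u\in D(\mathcal E)$, put
$$\xi_\varepsilon(\psi,u)_i=\varepsilon^{d/2-1}\sum_x\psi(\varepsilon x)\,\tau_{-x}\nabla_{x,i}u.$$
By Cauchy–Schwarz, $\|\xi_\varepsilon(\psi,u)\|_{\mathcal H}\le C_\psi\varepsilon^{-1}\mathcal E(u)^{1/2}$. For $U\in H^1(\mathbb R^d)$, direct computation gives
$$\xi_\varepsilon(\psi,Y_\varepsilon U)\to\sum_k\Big(\int\psi\,\partial_kU\Big)\kappa^k.\tag{17}$$

**Lemma 16.** *If $(v_\varepsilon)$ is null, then $\langle\xi_\varepsilon(\psi,v_\varepsilon),\omega^j\rangle\to0$.*

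*Proof.* We may assume $\psi\ge0$. We construct local functions $g_\varepsilon$ such that $\mathrm dg_\varepsilon-\xi_\varepsilon(\psi,v_\varepsilon)\to0$ weakly in $\mathcal H$. This suffices, because $\mathrm dg_\varepsilon\perp\omega^j$.

Let $\hat\psi(x)=\psi(\varepsilon[x])$, where $[x]$ is the corner of the grid cube containing $x$. The level sets $Q_s=\{\hat\psi>s\}$ are regular, and finite for $s\ge0$. Adapting the spatial cutoff of [JLQY], define
$$M=\int_0^{\|\psi\|_\infty}E_{Q_s}\,ds,\qquad g_\varepsilon=\varepsilon^{d/2-1}Mv_\varepsilon.$$

*Boundedness.* There is a constant $K$ such that, unless $|s-\hat\psi(x)|\le K\varepsilon$, the set $N_x$ is contained in $Q_s$ or disjoint from it. Since $E_{Q_s\cup N_x}$ commutes with $\nabla_{x,i}$,
$$\|\nabla_{x,i}E_{Q_s}u\|\le\|\nabla_{x,i}u\|+C\,\mathbf 1\{|s-\hat\psi(x)|\le K\varepsilon\}\,\|E_{Q_s\cup N_x}u-E_{Q_s}u\|.$$
When the indicator is nonzero, $N_x\subset Q_{s-C\varepsilon}$. Integrate in $s$, apply Cauchy–Schwarz, and sum over bonds using Lemma 9:
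$$\mathcal E(Mu)\le C\mathcal E(u)+C\varepsilon\int_0^{\|\psi\|_\infty}\big(\|E_{Q_{s-C\varepsilon}}u\|^2-\|E_{Q_s}u\|^2\big)ds\le C\mathcal E(u)+C\varepsilon^2\|u\|^2.$$
The sum defining $\mathrm dg_\varepsilon$ has $O(\varepsilon^{-d})$ nonzero terms. Hence $\mathrm dg_\varepsilon$ is bounded in $\mathcal H$.

*Weak convergence.* It now suffices to test component $i$ against a local function $F$. Let $f=\nabla_{0,i}^*F$, with the adjoint taken in $L^2(\mu)$. This function is local, and $\mu_{\{0,e_i\}}f=0$. Since $M$ is symmetric,
$$\mu\Big(F\,\big(\mathrm dg_\varepsilon-\xi_\varepsilon(\psi,v_\varepsilon)\big)_i\Big)=\varepsilon^{d/2}\sum_x\mu(v_\varepsilon;f_x),\tag{18}$$
where
$$f_x=\varepsilon^{-1}\int_0^{\|\psi\|_\infty}\big(E_{Q_s}\tau_xf-\mathbf 1\{s<\psi(\varepsilon x)\}\tau_xf\big)\,ds.$$
The integrand vanishes unless $|s-\psi(\varepsilon x)|\le C\varepsilon$, and $f_x=0$ for $|x|>C/\varepsilon$. Thus $\|f_x\|_\infty\le C$, and (8) gives $\operatorname{osc}_yf_x\le Ce^{-\gamma|x-y|}$.

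Let $f_{x,k}$ be $f_x$ with the spins outside $x+B_k$ set to zero. Then $\operatorname{osc}_y(f_x-f_{x,k})\le Ce^{-c\max(k,|x-y|)}$. By (10),
$$\operatorname{Var}\Big(\varepsilon^{d/2}\sum_x(f_x-f_{x,k})\Big)\le Ce^{-ck}$$
uniformly in $\varepsilon$. For fixed $k$, each $\tau_{-x}f_{x,k}$ is a combination, with bounded coefficients, of the finitely many indicators of configurations in $B_k$. Corollary 15(b) and Cauchy–Schwarz give $\varepsilon^{d/2}\sum_x\mu(v_\varepsilon;f_{x,k})\to0$. Letting $k\to\infty$ shows that (18) tends to zero. ∎

**Proposition 17.** *Let $\mathcal A=\nabla\cdot D\nabla$. For every $\phi\in L^2(\mathbb R^d)$ and $t>0$,*
$$\|P_{t/\varepsilon^2}Y_\varepsilon\phi-Y_\varepsilon e^{t\mathcal A}\phi\|\to0.$$

*Proof.* Fix $\lambda>0$ and put $u_\varepsilon=(\lambda-\varepsilon^{-2}\mathcal L)^{-1}Y_\varepsilon\phi$. Then $\|u_\varepsilon\|\le C\|\phi\|_2$ and $\mathcal E(u_\varepsilon)\le C\varepsilon^2\|\phi\|_2^2$. Every sequence $\varepsilon\to0$ has a subsequence along which
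$$\mu(u_\varepsilon Y_\varepsilon\psi)\to\chi\int\psi\,T\phi\qquad\text{for all }\phi,\psi\in L^2(\mathbb R^d),$$
for some bounded operator $T$. The left side is invariant under simultaneous translation of $\phi$ and $\psi$ by $\varepsilon\mathbb Z^d$. So $T$ commutes with all translations, and hence preserves $H^1$.

Take $\phi,\psi\in C_c^\infty$ and put $U=T\phi$. By (15), the sequence $u_\varepsilon-Y_\varepsilon U$ is null. Choose centred local functions $g_j$ with $\|\kappa^j+\mathrm dg_j-\omega^j\|_{\mathcal H}\le\delta$, and set
$$G=Y_\varepsilon\psi+\varepsilon^{1+d/2}\sum_{j,x}\partial_j\psi(\varepsilon x)\,\tau_xg_j.$$
Then $\|G-Y_\varepsilon\psi\|=O(\varepsilon)$. Moreover $\nabla_{x,i}G$ vanishes for $|x|>C/\varepsilon$, and
$$\nabla_{x,i}G=\varepsilon^{1+d/2}\Big[\sum_j\partial_j\psi(\varepsilon x)\,\tau_x(\kappa^j+\mathrm dg_j)_i+O(\varepsilon)\Big].$$
Testing the resolvent equation against $G$ therefore gives
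$$\lambda\mu(u_\varepsilon Y_\varepsilon\psi)+\sum_j\langle\xi_\varepsilon(\partial_j\psi,u_\varepsilon),\kappa^j+\mathrm dg_j\rangle=\chi\int\phi\psi+o(1).$$
Replacing $\kappa^j+\mathrm dg_j$ by $\omega^j$ costs $O(\delta)$. Let $\varepsilon\to0$, using Lemma 16 and (17), and then let $\delta\to0$. We obtain
$$\lambda\int U\psi+\int\nabla\psi\cdot D\nabla U=\int\phi\psi.$$
Thus $T=(\lambda-\mathcal A)^{-1}$, independently of the subsequence.

The functions $s\mapsto(\lambda+s)^{-1}$, $\lambda>0$, span a dense subspace of $C_0[0,\infty)$. By the spectral theorem,
$$\mu(Y_\varepsilon\psi\,P_{t/\varepsilon^2}Y_\varepsilon\phi)\to\chi\int\psi\,e^{t\mathcal A}\phi\qquad(\phi,\psi\in L^2).$$
Expand the squared norm in the statement, and use this limit at times $t$ and $2t$ together with (15). ∎

*Proof of Theorem 2.* For $\phi\in L^1\cap L^2$, the triangle inequality gives $\Phi(Y_\varepsilon\phi)\le C\varepsilon^{-d/2}\|\phi\|_1$. Propositions 13 and 17 then give $\|e^{\mathcal A}\phi\|_2\le C\|\phi\|_1$. Taking an approximate identity shows that $\int e^{-2q\cdot Dq}\,dq<\infty$. Hence $D$ is positive definite.

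Put $\varepsilon=t^{-1/2}$ and $\ell=\lfloor\delta\sqrt t\rfloor$. By (16), $t^{d/4}(\operatorname{Av}_\ell\eta_0-\rho)=Y_\varepsilon\phi_{\varepsilon,\ell,0}$. As $t\to\infty$, $\phi_{\varepsilon,\ell,0}$ converges in $L^2$ to $\phi^\delta=\delta^{-d}\mathbf 1_{[\delta,2\delta]^d}$. As $\delta\to0$, $e^{\mathcal A}\phi^\delta$ converges in $L^2$ to $p_1$. Corollary 15(a) and Proposition 17 therefore give
$$\Big\|t^{d/4}(P_tf-\mu f)-\frac{m(f)}\chi\,Y_\varepsilon p_1\Big\|\to0.$$
Replacing cell averages of $p_1$ by point values changes $Y_\varepsilon p_1$ by $o(1)$ in $L^2(\mu)$. This proves (1).

Finally, $\mu(\tau_xg;P_{2t}f)=\mu(\tau_xP_tg;P_tf)$. By the last display and the uniformity in (15), this equals
$$t^{-d/2}\Big[\frac{m(f)m(g)}\chi\int p_1(y-\varepsilon x)\,p_1(y)\,dy+o(1)\Big]=\frac{m(f)m(g)}\chi\,p_{2t}(x)+o(t^{-d/2}),$$
uniformly in $x$. This is (3). Taking $g=f$ and $x=0$ gives (2). ∎
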